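\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\z}{\mathfrak z}
\newcommand{\uu}{\mathfrak u}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tf}{\widetilde f}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ct}{\mathbin{\lrcorner}}

\begin{document}

\title[Algebraic approximations of fibred K\"ahler manifolds]{Algebraic approximations of K\"ahler manifolds with projective base and fibres}
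\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold which admits a dominant meromorphic map to a projective variety with Moishezon general fibre. We prove that $X$ has arbitrarily small projective deformations. Nothing is assumed about the dimension, the degenerate fibres or the canonical bundle. The result contains the theorems of Kodaira and Lin on manifolds of algebraic codimension one, and the theorem of Lin on fibrations in abelian varieties over a curve.

In particular, a rigid manifold of this kind is projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}

A compact K\"ahler manifold can lose or acquire projectivity under an arbitrarily small deformation.

Rogov \cite{Rog} showed that a flat K\"ahler manifold has non-algebraic deformations exactly when it carries a non-zero holomorphic $2$-form. He deduced the theorem of Catanese and Demleitner \cite{CD} that rigid flat K\"ahler manifolds are projective. Behind this last statement stands the problem of Kodaira: which compact K\"ahler manifolds have {\it algebraic approximations}, that is, arbitrarily small projective deformations?

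Flat manifolds do, and so do all numerically $K$-trivial K\"ahler varieties with log terminal singularities (\cite{BGL}, Theorem B). However, the answer depends on the bimeromorphic model. Voisin \cite{V1} found blow-ups of complex tori which are not homotopy equivalent to projective manifolds. She later found uniruled manifolds all of whose smooth models have this property \cite{V2}.

Positive results which allow arbitrary modifications are known for surfaces \cite{Kod} and threefolds \cite{L3}. In higher dimension the closest results are two theorems of Lin. They give algebraic approximations when the algebraic dimension $a(X)$ equals $\dim X-1$ \cite{L1}, and when $X$ is bimeromorphic to a fibration in abelian varieties over a curve \cite{L2}. In the first theorem the fibre has dimension one, and in the second the base has dimension one. Smooth families of tori and elliptic fibrations were studied earlier in \cite{Cl} and \cite{CHL}.

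We call a compact K\"ahler manifold {\it projectively fibred} if it has a dominant meromorphic map to a projective variety whose general fibre is Moishezon. In Theorem~\ref{main} we show that every projectively fibred manifold has algebraic approximations. Both theorems of Lin are special cases. By Voisin's examples, neither the hypothesis on the base nor the one on the fibre can be dropped.

There is also a topological motivation. A recent preprint of Jiang and Li \cite{JL} realises every K\"ahler group as the fundamental group of a projective manifold, while Voisin's examples show that the homotopy type cannot be realised in general. For projectively fibred manifolds our theorem realises even the diffeomorphism type.

The paper is arranged as follows. In the rest of this section we collect the results we use, describe the fibres of the algebraic reduction and give examples. Section~\ref{mainsection} contains the precise statement, the classical construction which it extends, and the proof. In Section~\ref{last} we apply the theorem to manifolds built from tori and flat manifolds.

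\subsection{Projectively fibred K\"ahler manifolds}

A {\it fibration} is a proper surjective holomorphic map with connected fibres. If a space $P$ maps to $B$ and $U\subset B$, we write $P_U$ for the preimage of $U$. We freely use functorial resolution of singularities \cite{Wl}, flattening \cite{Hir}, stability of the K\"ahler property, and Moishezon's theorem that a K\"ahler Moishezon manifold is projective. We also need the following results.

\begin{thrm}\label{known}
\leavevmode
\begin{itemize}
\item[(1)] {\rm (Fujiki \cite{F1})} The Douady space of a compact K\"ahler manifold has countably many irreducible components. Its irreducible closed subvarieties are compact and bimeromorphic to compact K\"ahler manifolds.
\item[(2)] {\rm (Campana \cite{C1})} A compact K\"ahler manifold in which two general points lie on a connected compact curve is projective.
\item[(3)] {\rm (Takegoshi \cite{Tak})} If $g\colon P\to S$ is a fibration of a K\"ahler manifold over a Riemann surface, the sheaves $R^qg_*K_P$ are torsion-free. Hence, by duality, the sheaves $R^qg_*\OO_P$ are locally free.
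\item[(4)] {\rm (Zucker \cite{Zu})} In the same situation let $S$ be compact and let $g$ be smooth over the Zariski open set $j\colon S^\circ\to S$. If $\mathbb V=R^1g_*\Q|_{S^\circ}$ is polarisable, then $H^1(S,j_*\mathbb V)$ is a polarisable Hodge structure, compatibly with the Leray spectral sequence.
\item[(5)] {\rm (Horikawa \cite{Hor}, Ran \cite{Ran})} If $P\to X$ is a bimeromorphic morphism of compact complex manifolds, every small deformation of $P$ maps onto a deformation of $X$ by a fibrewise bimeromorphic morphism.
\end{itemize}
\end{thrm}

\begin{lemma}\label{ample}
Let $P$ be a compact K\"ahler manifold. Let $F\subset P$ be a smooth or simple normal crossing subvariety whose components $F_j$ are projective. Then there is a class $\alpha\in H^2(P,\Z)$ such that $\alpha^{2,0}$ and $\alpha^{0,2}$ vanish in $H^2(F,\CC)$, and near $F$ the class $\alpha$ is the Chern class of a line bundle which is ample on $F$.
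\end{lemma}
\begin{proof}
Let $K$ be the kernel of $H^2(P,\Q)\to\bigoplus H^2(F_j,\Q)$. By strictness of the weight filtration it is also the kernel of the restriction to $F$. The Hodge structure $H^2(P,\Q)/K$ is polarisable. It therefore splits as $M_0\oplus M_1$, where $M_0$ consists of Hodge classes and $M_1$ contains no non-zero Hodge class. Elements of $M_1$ have degree zero on every curve in $F$. By Kleiman's criterion, the $M_0$-component of a K\"ahler class is ample on each $F_j$. Approximate it by an element of $M_0$, lift this to $P$ and clear denominators to get $\alpha$.

The classes $\alpha^{2,0}$ and $\alpha^{0,2}$ lie in $K_\CC$. So on a neighbourhood $U$ which retracts onto $F$ we have $\alpha=\alpha^{1,1}$, and $\alpha$ maps to zero in $H^2(U,\OO)$.
\end{proof}

Every meromorphic map to a projective variety factors through the algebraic reduction. So $X$ is projectively fibred if and only if a holomorphic model of its algebraic reduction has projective general fibre. The almost homogeneity in the next lemma goes back to Campana \cite{C2} and Fujiki \cite{F2}.

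\begin{lemma}\label{structure}
Let $X$ be a compact K\"ahler manifold whose algebraic reduction $f\colon X\to B$ is holomorphic, with projective general fibre of dimension $d$. Then $\z=f_*T_{X/B}$ is a sheaf of commutative Lie algebras of rank $d$. For general $y\in B$, the group $\Aut^0(X_y)$ acts simply transitively on the complement of a divisor $D_y\subset X_y$.
\end{lemma}
\begin{proof}
By Theorem~\ref{known}(1) there is an irreducible compact space $\mathcal D$, dominating $B$, whose general point is a pair $(y,\epsilon)$ with $\epsilon\colon X_y\to\PP^n$ an embedding. The map $(y,\epsilon)\mapsto(y,\epsilon(X_y))$ to $B\times\Hilb(\PP^n)$ is meromorphic. Let $R$ be a projective model of its Stein factorisation. It carries an algebraic family of subvarieties of $\PP^n$, whose pull-back to $\mathcal D$ is bimeromorphic to that of $X$. Two general embeddings in one fibre of $\mathcal D\dashrightarrow R$ differ by an element of $\Aut^0(X_y)$.

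Suppose this group has no open orbit. By Rosenlicht's theorem the algebraic family has a rational function which is invariant and non-constant on the general fibre. It descends to a meromorphic function on $X\times_BR$. Restrict it to $X\times_BB'$, where $B'\subset R$ is a general subvariety generically finite over $B$. We get $a(X)>\dim B$, a contradiction.

Thus $f^*\z\to T_{X/B}$ is generically surjective. By GAGA, $\z$ has a basis of meromorphic sections. All meromorphic functions on $X$ come from $B$, so this basis remains independent at a general point of $X$. Hence $\z$ has rank $d$. Let $D$ be the horizontal part of the divisor where $f^*\z\to T_{X/B}$ degenerates. Then $X_y\setminus D_y=G/\Gamma$, with $G=\Aut^0(X_y)$ and $\Gamma$ finite.

For the same reason each $f_*\OO(mD)$ has rank one. So for very general $y$ all regular functions on $G/\Gamma$, and hence on $G$, are constant. The adjoint representation of $G$ is then trivial, and $\z$ is commutative. A commutative group acting faithfully acts freely on its open orbit.
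\end{proof}

\subsection{Examples.}\label{examples}
\begin{itemize}
\item[(1)] Every compact K\"ahler manifold with $a(X)\ge\dim X-1$ is projectively fibred, because compact curves are projective.
\item[(2)] A complex torus is projectively fibred exactly when it is an extension of one abelian variety by another.
\item[(3)] Let $T$ be a non-algebraic $2$-torus containing an elliptic curve $E$. Let $L$ be a flat line bundle on $T$ of infinite order on $E$, and let $\mathcal V$ be an extension of $\OO_T$ by itself which is non-split on $E$. The threefolds $\PP(\OO\oplus L)$ and $\PP(\mathcal V)$ are projectively fibred over $T/E$. This is their algebraic reduction, since the fibres have no elliptic fibration. The groups of Lemma~\ref{structure} are extensions of $E$ by $\mathbb G_m$ and by $\mathbb G_a$. So we cannot confine ourselves to abelian varieties.
\end{itemize}

\section{Algebraic approximations of projectively fibred manifolds}\label{mainsection}

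Here is the precise form of our result.

\begin{thrm}\label{main}
Let $X$ be a projectively fibred compact K\"ahler manifold. Then there is a smooth proper holomorphic family $\pi\colon\mathcal X\to\Delta$ over a ball $\Delta\subset\CC^r$ such that
\begin{itemize}
\item all the fibres $X_t=\pi^{-1}(t)$ are K\"ahler;
\item $X_0\simeq X$;
\item the set of $t\in\Delta$ for which $X_t$ is projective is dense.
\end{itemize}
\end{thrm}

\subsection{Tate--Shafarevich twists: classical theory}

Let $f\colon X\to B$ be a fibration whose vertical vector fields commute. A \v Cech cocycle $(v_{ij})$ with values in $f_*T_{X/B}$ defines a deformation of $X$: one glues the pieces $X_{U_i}$ by the automorphisms $\exp(tv_{ij})$. Kodaira \cite{Kod} used this for elliptic surfaces, and it underlies \cite{Cl,CHL,L1,L2}. For Lagrangian fibrations it gives the degenerate twistor families \cite{AR}.

For a K\"ahler principal elliptic bundle the parameter space is $H^1(B,\OO_B)$, and projective members are dense. Blowing up destroys vector fields. For example, let $T$ be as in Subsection~\ref{examples}(3), let $E'$ be an elliptic curve, and consider the bundle $T\times E'\to T/E\times E'$. After blowing up $\{0\}\times E'$, only one of its two parameters survives. Lin's strategy is to show that enough parameters survive and then to blow down, and we follow it.

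We find the surviving parameters in the Mumford--Tate group. An element $N$ of its unipotent radical acts on the cohomology of all compact K\"ahler manifolds at once, and kills the cohomology of projective ones. It produces a $1$-form on the base with values in the circle actions on the fibres. Because $N$ also acts on Douady spaces, this form is tangent, along each divisor of degeneration, to circle actions which extend. Its integrals over the edges of a triangulation of $B$ form the required cocycle.

Signs which depend only on orientation conventions play no role, and we suppress them.

\subsection{Non-polarisable Hodge structures.}

Finite direct sums of pure rational Hodge structures, not necessarily polarisable, form a Tannakian category. Let $\uu$ be the Lie algebra of the unipotent radical of its Tannaka group. The image of $\uu$ in $\operatorname{End}H$ is the Lie algebra of the unipotent radical of the Mumford--Tate group of $H$, and it is a Hodge substructure. Let $\uu^{1,-1}$ be the inverse limit of the $(1,-1)$-parts of these images; it surjects onto each of them. We use three formal properties.
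\begin{itemize}
\item The algebra $\uu$ acts on the cohomology of compact K\"ahler manifolds by derivations. The action commutes with pull-backs and Gysin maps.
\item It kills semisimple Hodge structures, in particular polarisable ones.
\item The Hodge structure $H/\uu H$ is always semisimple.
\end{itemize}
Fix $N\in\uu^{1,-1}$ until the end of Subsection~\ref{construction}.

Let $g\colon P\to S$ be a fibration of a compact K\"ahler manifold over a smooth curve, with projective general fibre of dimension $d$. Let $s$ be a regular value and $u\in T_sS$. Contraction of a class $\beta\in H^{d+1,d-1}(P)$ with a lift of $u$ gives
\[
\beta(u)\in H^{d,d-1}(P_s)=H^1(P_s,\OO)^*=F^0H_1(P_s,\CC).
\]
Equivalently, $\langle\beta(u),\eta\rangle=g_*(\beta\wedge\eta)(u)$ for every germ $\eta$ of a section of $R^1g_*\OO$. In this formula $\beta$ may be represented by a current. Choose $\zeta\in H^{d,d}(P)$ with $\int_{P_s}\zeta=1$ and put
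\[
\vartheta_P(u)=(N\zeta)(u)\in F^0H_1(P_s,\CC).
\]

\begin{lemma}\label{functorial}
The class $\vartheta_P(u)$ does not depend on $\zeta$. If $\varphi\colon P'\to P$ is a holomorphic map of two such fibrations over $S$, then $\varphi_*\vartheta_{P'}(u)=\vartheta_P(u)$.
\end{lemma}
\begin{proof}
The second statement follows from the first and the projection formula, by taking $\zeta=\varphi_*\zeta'$. For the first we may assume $d\ge1$. We must show that $(N\zeta)(u)=0$ when $\zeta$ has degree zero on the fibres. By continuity it is enough to represent $N\zeta$ by a current supported on finitely many fibres.

Let $V\subset H^2(P,\Q)$ be spanned by the components of fibres, and let $L^1\supset V$ be the kernel of the restriction to $P_s$. The variation $\mathbb V=R^1g_*\Q$ is polarised by a class from Lemma~\ref{ample}. The Leray spectral sequence embeds $L^1/V$ in $H^1(S,j_*\mathbb V)$. By Theorem~\ref{known}(4), $N$ maps $L^1_\CC$ into $V_\CC$.

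Let $\omega$ be a K\"ahler class. By Zariski's lemma, the kernel of the form $(D_a\cdot D_b\cdot\omega^{d-1})$ on the components of a fibre is spanned by the whole fibre. So we can make $\zeta$ orthogonal to $V$ by subtracting a combination of the classes $[D_a]\omega^{d-1}$. This changes $N\zeta$ by a combination of the classes $[D_a]N(\omega^{d-1})$, which are supported on fibres. Now $N\zeta\cdot\tau=-\zeta\cdot N\tau=0$ for all $\tau\in L^1$. By Poincar\'e duality, $N\zeta$ is the Gysin image of a class in $H^{d,d-2}(P_s)$.
\end{proof}

\subsection{An equidimensional model.}\label{model}

By Theorem~\ref{known}(5) we may replace $X$ by a K\"ahler modification. So we assume that the algebraic reduction $X\to B$ is holomorphic, that $B$ is smooth of positive dimension, and that $d\ge1$. Let $D$ be the divisor of Lemma~\ref{structure}. Vector fields lift to a functorial log resolution, so we may assume that $D$ has simple normal crossings. Choose a dense Zariski open set $B^\circ\subset B$ over which $(X,D)$ is a relative normal crossing pair with projective fibres, $\z$ is locally free, and $\z$ trivialises the relative tangent bundle exactly on the complement of $D$.

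Modify $B$ outside $B^\circ$, keeping it smooth and projective, so that the strict transforms of $X$ and $D$ become flat and $B\setminus B^\circ$ becomes a divisor $\bigcup B_k$. Let $f\colon Y\to B$ be the normalisation of the strict transform of $X$. From now on $D$ denotes the closure in $Y$ of $D_{B^\circ}$. All fibres of $f$ have dimension $d$, and those of $D\to B$ have dimension at most $d-1$.

Let $\tY\to Y$ be a functorial log resolution of $Y$, $D$ and the $f^{-1}(B_k)$. Write $\tf\colon\tY\to B$ for the projection. Let $\widetilde D$ be the resulting normal crossing divisor, which includes the exceptional divisors. The K\"ahler manifold $\tY$ maps bimeromorphically onto $X$. The spaces $Y$ and $\tY$ have the same commutative sheaf $\z$ of vertical vector fields, and these fields preserve $D$ and $\widetilde D$.

Choose dense Zariski open sets $B_k^\circ\subset B_k$, contained in the smooth locus of $B\setminus B^\circ$, such that
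\begin{itemize}
\item $\tf$ is flat over a neighbourhood of $B_k^\circ$;
\item the strata of $\widetilde D$ which lie over $B_k$ are smooth over $B_k^\circ$;
\item the direct images $R^qf_!\CC$ of $Y\setminus D\to B$ are locally constant on $B_k^\circ$.
\end{itemize}
We call $B^\circ$ and the $B_k^\circ$ the {\it good strata}.

Let $c$ be a point of a good stratum. We attach to it compact manifolds $F_j$ with Zariski open subsets $O_j$. For $c\in B^\circ$ there is one pair, $Y_c\supset Y_c\setminus D_c$. For $c\in B_k^\circ$ the $F_j$ are the non-exceptional components of $\tY_c$, and $O_j$ is the part of $F_j$ where $\widetilde D$ is smooth. In both cases $\bigsqcup O_j$ is open and dense in $Y_c\setminus D_c$.

\begin{lemma}\label{projective}
For $c\in B_k^\circ$, all infinitesimal neighbourhoods of $\tY_c$ are projective.
\end{lemma}
\begin{proof}
Let $U$ be a small disc through $c$ transverse to $B_k$. Then $\tY_U$ is smooth. Apply Lemma~\ref{ample} to a smooth fibre over $U$. The resulting class is of type $(1,1)$ on all smooth fibres, so by Theorem~\ref{known}(3) it comes from a line bundle on $\tY_U$. This bundle is ample on one fibre, so $\tY_U\to U$ is bimeromorphic to a projective morphism. Hence the components of $\tY_c$ are Moishezon, and therefore projective. Now apply Lemma~\ref{ample} to their union.
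\end{proof}

Let $\Lambda\subset\z$ be the sheaf of vector fields whose time-one flow is the identity. Its sections are circle actions. Put $\Lambda_\CC=\Lambda\otimes_\Z\CC$ and
\[
\HH=R^{2d-1}f_!\CC,\qquad \HH_c=H^{2d-1}(Y_c,D_c;\CC).
\]
Poincar\'e duality and extension by zero give maps $e_j\colon H_1(O_j,\CC)\to\HH_c$.

The space $Y$ is finite over $X\times B$. Let $\omega$ be a K\"ahler form on $X\times B$, normalised so that the general fibre of $f$ has volume $\int\omega^d=1$. We use the same letters for forms and their pull-backs. Put $\nu_j=\int_{F_j}\omega^d>0$. The form $\omega^d$ defines a section of $R^{2d}f_*\CC=R^{2d}f_!\CC$. Pulling it back by a circle action and integrating over the circle defines a map of sheaves $\iota\colon\Lambda_\CC\to\HH$. On a good stratum
\begin{equation}\label{iota}
\iota(\kappa)=\sum_j\nu_j\,e_j(o_j(\kappa)),
\end{equation}
where $o_j(\kappa)\in H_1(O_j,\CC)$ is the class of an orbit.

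Over $B^\circ$, act by $\exp$ on a local section of $Y\setminus D$. This gives a local biholomorphism from the total space of $\z$ to $Y\setminus D$, which is the universal covering on each fibre. So $\Lambda|_{B^\circ}$ is the local system of the groups $H_1(Y_y\setminus D_y,\Z)$, and $\iota$ is an isomorphism there. Writing $j\colon B^\circ\to B$ for the inclusion, we obtain
\[
\rho\colon\HH\to j_*j^*\Lambda_\CC,
\]
and $\rho\circ\iota$ is the natural inclusion of $\Lambda_\CC$.

Finally, let $\sigma$ be the holomorphic $2$-form on $X\times B$ with class $N[\omega]$, and put
\[
\Psi=d\cdot\sigma\wedge\omega^{d-1}.
\]
This is a closed form of type $(d+1,d-1)$ with class $N[\omega^d]$. Since $F_j$ is projective, $\sigma$ vanishes on it. Let $u$ be a tangent vector to the good stratum at $c$. Contracting $\Psi$ with a lift of $u$ gives a closed $(d,d-1)$-form $u\ct\Psi$ on $F_j$, independent of the lift. It vanishes on $F_j\setminus O_j$, so it defines a class
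\[
\theta_j(u)=\nu_j^{-1}[u\ct\Psi]\in H^{2d-1}_c(O_j,\CC)=H_1(O_j,\CC).
\]
This class annihilates logarithmic $1$-forms for reasons of type, so it lies in $F^0$. We define a smooth $\HH$-valued $1$-form on each good stratum by
\begin{equation}\label{theta}
\theta(u)=\sum_j\nu_j\,e_j(\theta_j(u)).
\end{equation}

\subsection{Circle actions near the degenerate fibres.}

\begin{lemma}\label{hartogs}
The sheaf $\Lambda$ is locally constant along each $B_k^\circ$. A section of $j_*j^*\Lambda_\CC$ over an open set $U$ belongs to $\Lambda_\CC(U)$ as soon as its germs at all points of $U\cap\bigcup B_k^\circ$ belong to $\Lambda_\CC$.
\end{lemma}
\begin{proof}
Let $U$ be a small ball centred on $B_k^\circ$, and let $v$ be a vector field on $Y_{U\setminus B_k}$ which extends near one fibre over $B_k$. Every component of $Y_{U\cap B_k}$ maps onto $U\cap B_k$, because $f$ is equidimensional. By the identity theorem for Laurent coefficients, $v$ extends across the general point of each component. Since $Y$ is normal, $v$ extends to $Y_U$. This proves the first statement.

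For the second we may assume that $U$ is connected. Write the section as $\sum z_a\kappa_a$, with $\kappa_a\in\Lambda(U\cap B^\circ)$ and with $z_a\in\CC$ linearly independent over $\Q$. By hypothesis each vector field $\kappa_a$ extends over $U\cap\bigcup B_k^\circ$. The remaining subset of $Y_U$ has codimension at least two.
\end{proof}

For $c\in B_k^\circ$ let $Z_m(c)\subset\tY$ be the preimage of the $m$-th infinitesimal neighbourhood of $c$ in $B$. It is a projective scheme by Lemma~\ref{projective}. Let $A_m(c)$ be the identity component of its group of automorphisms over $B$.

\begin{lemma}\label{formal}
For large $m$ the image of $A_m(c)\to A_0(c)$ is a fixed commutative algebraic group $G_0$. It preserves each $O_j$, and every class in $H_1(G_0,\Z)$ is induced by an element of $\Lambda_c$.
\end{lemma}
\begin{proof}
Let $G_m\subset A_m(c)$ be the stable image of the groups $A_{m'}(c)$ for $m'\ge m$. By the theorem on formal functions and the Artin--Rees lemma, $\varprojlim\Lie A_m(c)$ is the completion $\widehat\z_c$. So $\Lie G_m$ is the image of $\z_c$. Hence $G_m$ is commutative, and $G_0$ preserves the $O_j$.

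The maps $G_{m+1}\to G_m$ are surjective, and their kernels are vector groups. They therefore identify the groups $H_1(G_m,\Z)=\ker(\exp\colon\Lie G_m\to G_m)$. A class in $H_1(G_0,\Z)$ thus gives an element $\widehat\kappa\in\widehat\z_c$ whose time-one flow is trivial to all orders.

Choose generators $v_1,\dots,v_p$ of $\z$ on a neighbourhood $U$ of $c$. As $\tf$ is proper and flat over $U$, the condition that $\exp(\sum a_iv_i)$ be the identity on $\tY_y$ defines a closed analytic subspace of $U\times\CC^p$. The field $\widehat\kappa$ gives a formal section of this subspace at $c$. By Artin's theorem \cite{Art} there is a convergent section with the same value at $c$. This is the required element of $\Lambda_c$.
\end{proof}

The next proposition is the main step. The space $I$ in its proof is a compactified torsor of isomorphisms with an algebraic family, as in \cite{F2} and in the theory of binding groups in model theory.

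\begin{prop}\label{key}
For $c\in B_k^\circ$ and $u\in T_cB_k$ we have $\rho(\theta(u))\in\Lambda_c\otimes\CC$.
\end{prop}
\begin{proof}
By Lemma~\ref{hartogs} the condition is closed in $(c,u)$. Every direction is tangent to an algebraic curve. So it suffices to fix a smooth compact curve $S$ with a non-constant map to $B_k$ whose image meets $B_k^\circ$, and to treat tangent vectors at very general points of $S$. We denote a point of $S$ and its image by the same letter $c$. Let $\vartheta_j(u)$ be the image of $\theta_j(u)$ in $H_1(F_j,\CC)$.

{\bf Step 1.} Fix $m$. The schemes $Z_m(c)$ are the fibres of a closed subspace of $\tY\times S$. Consider the tuples
\[
(c,\ \epsilon,\ (x_j)_j),
\]
where $\epsilon\colon Z_m(c)\to\PP^n\times B$ is an embedding over $B$ and $x_j\in O_j$. They exist for general $c\in S$ by Lemma~\ref{projective}. Represent $\epsilon$ by its graph. By Theorem~\ref{known}(1) there is an irreducible compact variety $I$ which dominates $S$ and has a dense Zariski open subset consisting of such tuples. Choose $I$ of minimal dimension.

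The map
\[
h\colon(c,\epsilon,(x_j))\mapsto\bigl(c,\ \epsilon(Z_m(c)),\ (\epsilon(x_j))\bigr)
\]
is meromorphic on $I$, and its image is a projective variety. This image is a curve, since otherwise the preimage of a general hyperplane section would contain a smaller choice of $I$.

Replace $I$ by a K\"ahler modification, and let $I\to S'\to S$ be the Stein factorisation. A general fibre $I_s$ of $I\to S'$ is projective, because it is bimeromorphic to a subvariety in a product of Hilbert schemes of projective schemes. The map $h$ is constant on $I_s$. Fix a general tuple $(c,\epsilon_0,(x_j^0))$ in $I_s$. On a dense Zariski open subset $I_s^\circ\subset I_s$ we obtain a map
\[
I_s^\circ\to A_m(c),\qquad(c,\epsilon,(x_j))\mapsto a=\epsilon^{-1}\epsilon_0,
\]
and $x_j=a(x_j^0)$ for all $j$.

{\bf Step 2.} Over $S'$ the manifolds $F_j$ are the general fibres of compact K\"ahler manifolds $P_j\to S'$, obtained by resolving components of $\tY\times_BS'$. After a further modification of $I$, the points $x_j$ define holomorphic maps $I\to P_j$ over $S'$. Computing $\vartheta_{P_j}$ with $\zeta=\omega^d/\nu_j$, we find $\vartheta_{P_j}(u)=\vartheta_j(u)$. Lemma~\ref{functorial} gives
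\[
\vartheta_j(u)=(x_j)_*\vartheta_I(u)\quad\text{for all }j.
\]
The map $H_1(I_s^\circ)\to H_1(I_s)$ is surjective. Hence, for all but finitely many $c\in S$, the tuple $(\vartheta_j(u))_j$ lies in the image of the orbit map
\[
H_1(A_m(c),\CC)\to\bigoplus_jH_1(F_j,\CC).
\]

{\bf Step 3.} For very general $c$ this holds for every $m$. So $(\vartheta_j(u))_j$ comes from $H_1(G_0,\CC)$, with $G_0$ as in Lemma~\ref{formal}. The maps
\[
H_1(G_0)\to\bigoplus_jH_1(O_j)\to\bigoplus_jH_1(F_j)
\]
are morphisms of mixed Hodge structures. By strictness, $(\vartheta_j(u))_j$ comes from a class $\kappa\in F^0H_1(G_0,\CC)$. The kernel of the second map has type $(-1,-1)$, so this map is injective on $F^0$. Therefore $o_j(\kappa)=\theta_j(u)$ for all $j$. By Lemma~\ref{formal} we can lift $\kappa$ to $\Lambda_c\otimes\CC$. Comparing \eqref{iota} and \eqref{theta}, we get $\theta(u)=\iota(\kappa)$.
\end{proof}

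\subsection{Construction of the family.}\label{construction}

\begin{prop}\label{cocycle}
The form $\rho(\theta)$ on $B^\circ$ is closed. Its class in $H^1(B^\circ,\Lambda_\CC)$ is the restriction of a class $\kappa^N\in H^1(B,\Lambda_\CC)$.
\end{prop}
\begin{proof}
Choose a semi-algebraic triangulation of $B$ such that the good strata are unions of open simplices and the sheaves $R^qf_!\CC$ are constant on each open simplex. After a barycentric subdivision, every simplex whose interior lies in a good stratum has a vertex in that stratum. Let $U_s$ be the open star of a simplex $s$. The stars of the vertices cover $B$, their intersections are the $U_s$, and $\HH(U_s)$ is the stalk of $\HH$ at an interior point of $s$. We compute homology with subanalytic chains, over which smooth forms can be integrated and Stokes' formula holds.

{\bf Step 1.} Let $e$ be an oriented edge. The form $\Psi$ vanishes on the fibres of $f$, since it has type $(d+1,d-1)$. It vanishes on $D_e$, which has real dimension at most $2d-1$. So it defines a class
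\[
\psi_e\in H^{2d}(Y_e,\,D_e\cup Y_{\partial e};\,\CC)=H^1_c(\mathring e,\HH)=\HH(U_e).
\]
If the interior $\mathring e$ lies in a good stratum, then
\begin{equation}\label{integral}
\psi_e=\int_e\theta.
\end{equation}
Indeed, evaluate $\Psi$ on a relative cycle. The part of the cycle in the two end fibres contributes nothing, so the value is the limit of the values over compact subarcs of $\mathring e$. Over such a subarc the complement of the sets $O_j$ has dimension less than $2d$, and \eqref{integral} is Fubini's theorem on the smooth families of the $F_j$.

Put $\kappa_e=\rho(\psi_e)\in\Lambda_\CC(U_e\cap B^\circ)$.

{\bf Step 2.} We show that $(\kappa_e)$ is a cocycle. Let $D'$ be a component of $D$. After resolution, its Stein factorisation is a fibration $p\colon D'\to B'$ of a K\"ahler manifold over a projective manifold. The closed $(2,0)$-current $p_*\Psi$ is a holomorphic form. Its class is $N(p_*[\omega^d])$, which is zero because $B'$ is projective. Thus
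\begin{equation}\label{vanish}
p_*\Psi=0.
\end{equation}

Let $s$ be a triangle with interior in $B^\circ$. The coboundary of $\psi$ on $s$ lies in
\[
\HH(U_s)=H^{2d+1}(Y_s,\,D_s\cup Y_{\partial s};\,\CC).
\]
Take a relative cycle and write its boundary as $\Xi+\Xi'$, with $\Xi$ in $Y_{\partial s}$ and $\Xi'$ in $D_s$. The value of the coboundary on this cycle is $\int_\Xi\Psi=-\int_{\Xi'}\Psi$. The chain $\Xi'$ has top dimension in $D_s$, and its boundary lies over $\partial s$. So it is a combination of the families over $s$ of irreducible components of $D_y$. By \eqref{vanish} its integral is zero. The same argument for arbitrary small triangles in $B^\circ$ shows that $\theta$ is closed there.

Any other triangle $s$ is a face of a tetrahedron whose fourth vertex lies in $B^\circ$. The cocycle relations on the other three faces imply the relation for $s$ on the star of the tetrahedron. Since $U_s\cap B^\circ$ is connected, the relation holds on all of $U_s\cap B^\circ$.

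{\bf Step 3.} We show that $\kappa_e\in\Lambda_\CC(U_e)$. Suppose first that $\mathring e\subset B_k^\circ$. By \eqref{integral}, Proposition~\ref{key} and Lemma~\ref{hartogs}, the germs of $\kappa_e$ lie in $\Lambda_\CC$ along the connected set $U_e\cap B_k^\circ$.

Now let $e=[a,b]$ be any other edge and let $y\in U_e\cap B_k^\circ$. The simplex whose interior contains $y$ has $e$ as a face and has a vertex $l\in B_k^\circ$. Near $y$ we have $\kappa_{[a,b]}=\kappa_{[a,l]}+\kappa_{[l,b]}$, and both edges on the right have interior in $B_k^\circ$. So the germ of $\kappa_e$ at $y$ lies in $\Lambda_\CC$. Lemma~\ref{hartogs} gives $\kappa_e\in\Lambda_\CC(U_e)$.

Let $\kappa^N$ be the class of this \v Cech cocycle. The set $B^\circ$ retracts onto the subcomplex spanned by the vertices in $B^\circ$. On this subcomplex the cocycle is given by \eqref{integral}, which proves the last assertion.
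\end{proof}

Let $v\colon\Lambda_\CC\to\z$ be the $\CC$-linear extension of the inclusion $\Lambda\subset\z$. Using complex conjugation on $\Lambda_\CC$, put
\[
\xi^N=v\bigl(\overline{\kappa^N}\bigr)\in H^1(B,\z).
\]
Given $N_1,\dots,N_r\in\uu^{1,-1}$, choose cocycles representing the $\xi^{N_a}$ on a common cover $(U_i)$. Glue the spaces $\tY_{U_i}\times\CC^r$ by the exponential of $\xi_t=\sum t_a\xi^{N_a}$. The gluing is consistent because $\z$ is commutative. We obtain a smooth proper family of manifolds $\tY_t\to B$, parametrised by $t\in\CC^r$, with $\tY_0=\tY$.

\subsection{Algebraic points in the family.}

Apply Lemma~\ref{ample} to a smooth fibre of $\tf$. We obtain a class $\alpha\in H^2(\tY,\Q)$ which is of type $(1,1)$ on all smooth fibres and is ample on the fibres over a non-empty open set $U_0\subset B$. Let $L^1\subset H^2(\tY,\Q)$ be the kernel of the restriction to a smooth fibre. We are free to change $\alpha$ by elements of $L^1$.

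Let $C\subset B$ be a general complete intersection curve of a fixed large degree which meets $U_0$; if $B$ is a curve, take $C=B$. Then $\tY_C$ is smooth. Write $g\colon\tY_C\to C$ for the projection and $\mathcal E=R^1g_*\OO$. By Theorem~\ref{known}(3), $\alpha$ maps to zero in $R^2g_*\OO$. So a multiple of $\alpha$ is a Chern class locally over $C$, and
\[
\alpha^{0,2}\in H^1(C,\mathcal E)\subset H^2(\tY_C,\OO).
\]
Contraction of vector fields with these local Chern classes sends $\xi\in H^1(B,\z)$ to a class $\xi\ct\alpha\in H^1(C,\mathcal E)$. Since $\mathcal E$ is torsion-free, this class depends only on $\alpha$ modulo $L^1$.

\begin{lemma}\label{period}
In $H^2(\tY_C,\OO)$ we have $\xi^N\ct\alpha=\overline{N\alpha^{1,1}}$.
\end{lemma}
\begin{proof}
A circle action $\kappa$ defines a derivation $\kappa\ct$ of degree $-1$ on cohomology. Let $\omega'$ be a K\"ahler class on $\tY$, and let $\sigma'$ be the holomorphic form with class $N\omega'$. Let $u$ be a tangent vector at a general point $y\in C$, and put $\kappa=\rho(\theta(u))$. The orbit class of $\kappa$ in $H_1(\tY_y,\CC)$ is $\vartheta_{\tY_C}(u)$. By Lemma~\ref{functorial} we may compute this class with $\omega'$ in place of $\omega$. So in the cohomology of $\tY_y$
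\[
d\cdot(\kappa\ct\omega')\,\omega'^{\,d-1}=\kappa\ct\omega'^{\,d}=d\cdot(u\ct\sigma')\,\omega'^{\,d-1}.
\]
The hard Lefschetz theorem gives $\kappa\ct\omega'=u\ct\sigma'$. By linearity the same holds with $\alpha^{1,1}$ in place of $\omega'$ and with $[\sigma']=N\alpha^{1,1}$. Note that $\alpha$ and $\alpha^{1,1}$ agree on smooth fibres.

Let $C^\circ\subset C$ be a small affine Zariski open subset. The form $u\mapsto u\ct\sigma'$ represents the Leray class of $\sigma'$ in $H^1(C^\circ,R^1g_*\CC)$. Since $C$ is a curve, $\kappa^N\ct\alpha\in H^1(C,R^1g_*\CC)$ lifts to a class $\tau\in H^2(\tY_C,\CC)$. By Proposition~\ref{cocycle} and the computation above, $\tau-[\sigma']$ vanishes on $\tY_{C^\circ}$. It is therefore a combination of classes of divisors, and $\overline\tau^{\,0,2}=[\overline{\sigma'}]$.

It remains to see that $\overline\tau^{\,0,2}=\xi^N\ct\alpha$. For a circle action $\kappa$ and an invariant curvature form $\Theta$, the class $\kappa\ct[\Theta]$ is represented by a $1$-form with $(0,1)$-part $v(\kappa)\ct\Theta$. Extending this by linearity and applying it to the cocycle $\overline{\kappa^N}$ gives the claim.
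\end{proof}

\begin{lemma}\label{criterion}
Suppose that $\alpha^{0,2}+\xi_t\ct\alpha=w^{0,2}$ in $H^2(\tY_C,\OO)$ for some $w\in L^1$. Then the preimage of $C$ in $\tY_t$ is Moishezon.
\end{lemma}
\begin{proof}
Replacing $\alpha$ by a positive multiple of $\alpha-w$, we may assume that $w=0$ and that $\alpha$ is integral. Put $\mathcal P=\mathcal E/R^1g_*\Z$. The exponential sequence gives an exact sequence
\[
0\to\mathcal P\to R^1g_*\OO^*\to R^2g_*\Z\to R^2g_*\OO.
\]
Choose line bundles $L_i$ with Chern class $\alpha$ over the members of a fine cover of $C$. The cocycle $L_i\otimes L_j^{-1}$ represents the image of $\alpha^{0,2}$ in $H^1(C,\mathcal P)$.

The flow of a vertical vector field $v$ acts trivially on $\mathcal E$, because it does so on the smooth fibres. Differentiating along the flow shows that $\exp(v)^*L_i\otimes L_i^{-1}$ is the image of $v\ct\alpha$ in $\mathcal P$. So on the twisted manifold the cocycle $L_i\otimes L_j^{-1}$ represents the image of $\alpha^{0,2}+\xi_t\ct\alpha$, which is zero. After correcting the $L_i$ by sections of $\mathcal P$, we get a global section of $R^1g_{t*}\OO^*$. It comes from a line bundle, since $H^2(C,\OO^*)=0$.

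This line bundle is ample on some smooth fibre. The direct images of its powers are algebraic sheaves on $C$. Their meromorphic sections give a bimeromorphic map onto a subvariety of $\PP^n\times C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The kernel $K$ of the restriction $H^2(\tY,\Q)\to H^2(\tY_C,\Q)$ is the same for all general $C$, since the $\tY_C$ form a connected smooth family. Let $K'\subset L^1$ be the preimage of the space of Hodge classes in $L^1/K$. Put
\[
L=L^1/K',\qquad M=(\Q\alpha+L^1)/K'.
\]
As in the proof of Lemma~\ref{functorial}, Theorem~\ref{known}(4) shows that $L$ is polarisable. The Hodge structure $M$ is an extension of $\Q(-1)$ by $L$, and $M^{0,2}$ maps to $H^2(\tY_C,\OO)$ for every general $C$.

The algebra $\uu$ kills $L$ and $M/L$. So its image in $\operatorname{End}M$ is a Hodge substructure of $\operatorname{Hom}(M/L,L)$. Thus $W=\uu\alpha$ is a Hodge substructure of $L$, and $W^{2,0}=\uu^{1,-1}\alpha$. As $M/W$ is semisimple, we can change $\alpha$ by an element of $L^1$ so that its image in $M/W$ is a Hodge class. Then $\alpha^{0,2}\in W^{0,2}$.

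Choose $N_1,\dots,N_r\in\uu^{1,-1}$ such that the elements $N_a\alpha=N_a\alpha^{1,1}$ of $M_\CC$ form a basis of $W^{2,0}$. Consider the corresponding family $\tY_t$. By Lemma~\ref{period}, the class $\alpha^{0,2}+\xi_t\ct\alpha$ is the restriction to $\tY_C$ of
\[
\Phi(t)=\alpha^{0,2}+\sum_at_a\,\overline{N_a\alpha}\ \in W^{0,2}.
\]
The map $\Phi\colon\CC^r\to W^{0,2}$ is an affine isomorphism which does not depend on $C$. The projection $W_{\mathbb R}\to W^{0,2}$ is surjective, so the set
\[
\mathcal R=\{t\in\CC^r\mid\Phi(t)=w^{0,2}\text{ for some rational }w\in W\}
\]
is dense.

Let $t\in\mathcal R$. By Lemma~\ref{criterion}, the preimage in $\tY_t$ of every general $C$ is Moishezon. Two general points of $\tY_t$ lie in such a preimage, and hence on a connected compact curve. For small $t$ the manifold $\tY_t$ is K\"ahler, so it is projective by Theorem~\ref{known}(2).

By Theorem~\ref{known}(5), over a small ball $\Delta$ the family $\tY_t$ maps bimeromorphically onto a deformation $X_t$ of $X$. After shrinking $\Delta$ all $X_t$ are K\"ahler. For $t\in\mathcal R\cap\Delta$ they are also Moishezon, hence projective.
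\end{proof}

As in \cite{Rog}, holomorphic $2$-forms give a convenient criterion.

\begin{cor}\label{forms}
Let $X\to B$ be a fibration of a compact K\"ahler manifold over a projective variety. If every holomorphic $2$-form on $X$ vanishes on the general fibre, then $X$ has algebraic approximations.
\end{cor}
\begin{proof}
The image of $H^2(X,\Q)$ in the cohomology of a general fibre is of type $(1,1)$, and its real span contains a K\"ahler class. So the fibre is projective by Kodaira's embedding theorem.
\end{proof}

We also obtain a counterpart of the theorem of Catanese and Demleitner.

\begin{cor}
A projectively fibred compact K\"ahler manifold is diffeomorphic to a projective manifold. If it is rigid, then it is projective.
\end{cor}
\begin{proof}
The fibres $X_t$ in Theorem~\ref{main} are diffeomorphic to $X$. If $X$ is rigid, they are biholomorphic to $X$ for small $t$.
\end{proof}

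\section{Examples of manifolds all of whose K\"ahler models have algebraic approximations}\label{last}

Voisin's counterexamples are obtained from tori by taking products, projective bundles, finite quotients and blow-ups. None of these operations leaves our class.

\begin{prop}\label{closed}
Let $X_1,\dots,X_n$ be projectively fibred compact K\"ahler manifolds. Let $P$ be a compact manifold with a surjective projective morphism onto $X_1\times\dots\times X_n$. Let $X$ be a compact K\"ahler manifold which receives a generically finite dominant meromorphic map from $P$. Then $X$ has algebraic approximations.
\end{prop}
\begin{proof}
The product is projectively fibred. So is $P$, since a space projective over a Moishezon space is Moishezon. The function field of $P$ is finite over that of $X$. Hence the general fibre of the algebraic reduction of $X$ is dominated by that of $P$, and is Moishezon. Apply Theorem~\ref{main}.
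\end{proof}

For instance, let $S_1,\dots,S_n$ be non-algebraic elliptic K3 surfaces or $2$-tori of algebraic dimension one. Their product has dimension $2n$ and algebraic dimension $n$. Every blow-up of every projective bundle over it has algebraic approximations. For $n\ge2$ both the base and the fibre of the algebraic reduction have dimension at least two.

Flat examples with $b_1=0$ come from Section~3 of \cite{Rog}. There, for a non-algebraic torus $S$ and an elliptic curve $E$, one finds a non-algebraic flat K\"ahler manifold with $b_1=0$ which is finitely covered by $E\times E\times S$. If $S$ is an extension of abelian varieties, Proposition~\ref{closed} applies to every K\"ahler manifold bimeromorphic to it.

\begin{rmk}
We do not know whether Theorem~\ref{main} extends to towers of three or more fibrations with projective fibres. Our family keeps the base and the fibres of the algebraic reduction fixed, and for a longer tower the fibres would have to move as well.
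\end{rmk}

\end{document}
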